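\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tm}{\widetilde{\mathfrak{m}}}
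\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Matrices with a fixed characteristic polynomial and a fixed entry]{An asymptotic formula for the number of integral matrices with a fixed characteristic polynomial and a fixed entry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be an irreducible monic polynomial of large degree $n$ over $\Z$ or $\F[\mathsf t]$, with primitive Galois group. We count, with a smooth weight at scale $T$, the integral matrices that have characteristic polynomial $\chi$ and one prescribed entry. The result is a Hardy--Littlewood formula with a power saving, whose local factors are slices of orbital integrals of $\mathfrak{gl}_n$. It implies a prime number theorem for the entries of these matrices. Over $\F[\mathsf t]$ it is unconditional, for every finite field $\F$ of characteristic prime to $2n$. Over $\Z$ it assumes a zero-free strip of width $O(1/n)$ for the Hecke $L$-functions of $\Q[x]/(\chi)$.

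The main step is a Weyl inequality on the variety studied by Eskin, Mozes, and Shah. We deduce it from the small-scale distribution of torus orbits in $\mathfrak{pgl}_n\rtimes\mathrm{PGL}_n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Integral points on a variety can usually be counted in two situations: when the number of variables is large compared with the degree, and when a group acts transitively. We study a family of varieties to which neither description applies.

Let $\fo$ be $\Z$ or $\F[\mathsf t]$, where $\F$ is a finite field. Let $k$ be its fraction field and $k_\infty$ the completion at infinity. Fix an irreducible monic $\chi\in\fo[x]$ of degree $n$, and put
\[
K=k[x]/(\chi),\qquad d=n(n-1)/2.
\]
Let $X$ be the scheme of $n\times n$ matrices with characteristic polynomial $\chi$. For $\fo=\Z$, Eskin, Mozes, and Shah \cite{EMS} proved that
\begin{equation}\label{eq:EMS}
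\#\{A\in X(\Z)\mid \|A\|\le T\}\sim c_\chi T^{d};
\end{equation}
see also \cite{Sha}. Jeon and Lee \cite{JL} expressed the constant through orbital integrals of $\mathfrak{gl}_n$ when $K$ is totally real, and treated totally real base fields when $n$ is prime.

We ask how the points in \eqref{eq:EMS} are shared among the values of one entry. Thus we count integral points on the hyperplane section
\begin{equation}\label{eq:section}
\{A\in X\mid A_{ij}=m\}.
\end{equation}
This is no longer a conjugacy class: the conjugations that preserve the function $A_{ij}$ preserve every $(A^l)_{ij}$. The expected count, of order $T^{d-1}$, is also smaller than the square root of the number of all integral matrices of size $T$.

\subsection{Backgrounds}
The systematic counting of integral points on affine homogeneous varieties goes back to \cite{DRS}. Borovoi and Rudnick \cite{BR}, and Wei and Xu \cite{WX}, showed that the main term is a product of local densities corrected by the Brauer group. This is the starting point of \cite{JL}.

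The proof of \eqref{eq:EMS} uses Ratner's theorems and gives no rate. A power saving for $n=3$ is due to Sarkar \cite{Sar}. For recent work on related counts, including upper bounds uniform in $\chi$, see \cite{BGS,Hab,LSZ}.

The section \eqref{eq:section} carries a proportion of about $1/T$ of the points of $X$, so equidistribution on $X$ with a small power saving does not detect it. In the same way, sieve methods on homogeneous varieties generally produce almost primes rather than primes \cite{NS}. We know of no earlier asymptotic formula for \eqref{eq:section}, or for prime entries on $X$, when $n\ge3$, even under the generalized Riemann hypothesis.

\subsection{Main results}
We work throughout under the following assumptions:
\begin{equation}\label{eq:assume}
\left\{
\begin{array}{l}
\textit{(1) $\operatorname{char}k\nmid 2n$, and $\chi$ is irreducible over $\overline{\F}(\mathsf t)$ if $k=\F(\mathsf t)$};\\
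\textit{(2) no field lies strictly between $k$ and $K$};\\
\textit{(3) $n\ge 20000$};\\
\textit{(4) if $k=\Q$, then $L(s,\kappa)\ne0$ for $\operatorname{Re}s>1-10^4/n$}\\
\qquad\textit{and every non-trivial unitary character $\kappa$ of $\A_K^\times/K^\times\A_\Q^\times$.}
\end{array}\right.
\end{equation}
Condition (2) holds if $n$ is prime or if $\chi$ has Galois group $S_n$. Condition (4) follows from the generalized Riemann hypothesis.

Fix indices $i,j$, possibly equal. Let $\mathrm M^\circ\subset \mathrm M_n(k_\infty)$ be the Zariski open set of matrices for which the $i$-th standard row vector and the $j$-th standard column vector are both cyclic. Fix $w\in C_c^\infty(\mathrm M^\circ)$. For $\tau\in k_\infty$ with $T=|\tau|$ large, and for $m\in\fo$, put
\[
N(m,\tau)=\sum_{\substack{A\in X(\fo)\\ A_{ij}=m}}w(A/\tau).
\]

\subsubsection{\textbf{Exponential sums on $X(\fo)$}}
Let $e$ be the standard character of $k_\infty/\fo$. For $\alpha\in k_\infty$ put
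\[
\mathcal S(\alpha)=\sum_{A\in X(\fo)}w(A/\tau)e(\alpha A_{ij}),\qquad
Q(\alpha)=\min_{a,b\in\fo,\ b\ne0}\max(|b|,\,T|b\alpha-a|).
\]
Dirichlet's theorem gives $Q(\alpha)\ll T^{1/2}$.

\begin{proposition}[see Proposition \ref{prop:minor}]\label{prop:intro}
Let $\varepsilon>0$. If $Q(\alpha)\ge T^\varepsilon$, then $\mathcal S(\alpha)\ll T^dQ(\alpha)^{-3}$.
\end{proposition}

The exponent must exceed $2$ for the circle method to apply. An unspecified positive exponent would not be enough.

\subsubsection{\textbf{Local integrals}}
For a finite prime $p$, let $d\mu_p$ be the invariant measure on $X(k_p)$ used in \cite{JL}. Then $\mu_p(X(\fo_p))$ is the orbital integral of the characteristic function of $\mathfrak{gl}_n(\fo_p)$. The invariant measure $d\mu_\infty$ is normalized in Section \ref{sec:unfold}.

Let $\cO_p$ be the density of the image of $d\mu_p|_{X(\fo_p)}$ under $y\mapsto y_{ij}$, and let $\cO_\infty$ be the density of the image of $w(y/\tau)\,d\mu_\infty(y)$. We show in Section \ref{sec:local} that these densities are continuous, that $\prod_p\cO_p(m)\asymp1$ uniformly in $m$, and that $\cO_\infty$ has scale $T^{d-1}$.

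\subsubsection{\textbf{Conclusion}}
\begin{theorem}\label{thm:main}
Assume \eqref{eq:assume}. There is $\delta>0$ such that, uniformly for $m\in\fo$,
\[
N(m,\tau)=\cO_\infty(m)\prod_p\cO_p(m)+O(T^{d-1-\delta}).
\]
\end{theorem}

For a prime element $m$ of $\fo$, put $\Lambda(m)=\log|m|$ if $k=\Q$ and $\Lambda(m)=\deg m$ otherwise. Put $\Lambda(m)=0$ for all other $m$.

\begin{corollary}\label{cor:main}
Assume \eqref{eq:assume}.
\begin{enumerate}
\item There is $c>0$ such that, for large $T$ and every $m\in\fo$ with $|m|\le cT$, at least $cT^{d-1}$ matrices $A\in X(\fo)$ satisfy $\|A\|\le T$ and $A_{ij}=m$.
\item If $w\ge0$ and $w$ is positive at some nilpotent matrix, then
\[
\sum_{A\in X(\fo)}w(A/\tau)\Lambda(A_{ij})\sim
\int w(y/\tau)\,d\mu_\infty\prod_p\frac{\mu_p\{y\in X(\fo_p)\mid p\nmid y_{ij}\}}{1-|p|^{-1}}.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
The results are unconditional over $\F[\mathsf t]$ and conditional over $\Z$. Zero-free half-planes for Hecke $L$-functions have recently been announced \cite{OAI,Liu}. The characters in (4) generally have infinite order, and we do not claim that those results cover them. We also do not obtain an asymptotic formula for weights whose support meets the complement of $\mathrm M^\circ$. No attempt has been made to optimize the bound on $n$.
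\end{remark}

We write $\mathcal S(\alpha)$ as an average of periods of a function along torus orbits in $\mathfrak{pgl}_n\rtimes\mathrm{PGL}_n$. The periods are bounded in three steps.
\begin{enumerate}
\item After averaging along a short piece of the orbit, the function is small outside a set of Haar measure $Q(\alpha)^{-cn^2}$.
\item The orbit is equidistributed at a scale which is an absolute power of $Q(\alpha)$. Hence it gives measure $o(1)$ to this set, and even to the union of many of its Hecke translates.
\item The spectral gap on the idele class group of $K$ improves $o(1)$ to $Q(\alpha)^{-3}$.
\end{enumerate}

Several ideas come from earlier work. Averaging along part of an orbit before applying H\"older's inequality is Venkatesh's method \cite{Ven}. The adelic setting and the use of Hecke's unfolding in the cusp follow \cite{ELMV}. That ergodicity of a commuting action forces invariance of conditional measures is a basic principle of measure rigidity \cite{KS,Lin}. We implement it by an entropy argument over auxiliary primes in the spirit of \cite{Tao}. The conjugates of $\mathrm{PGL}_n$ excluded in Section \ref{sec:bundle} play the role of the Hecke correspondences in \cite{Kha}.

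\vspace{1em}
\textbf{Organization.}
Section \ref{sec:X} introduces the torus orbits, and Section \ref{sec:small} proves their small-scale equidistribution. The exponential sums are estimated in Section \ref{sec:sums} and the local integrals in Section \ref{sec:local}. Section \ref{sec:main} combines these estimates.

\subsection{Notations}
\begin{itemize}
\item $\A$ is the adele ring of $k$, $\hat\fo=\prod_p\fo_p$, and $\F_p=\fo/p$ has $|p|$ elements. The set $S_0$ consists of $\infty$ and the primes dividing $n\operatorname{disc}\chi$.
\item We extend $e$ to a character $\prod_v e_v$ of $\A/k$ trivial on $\hat\fo$. The groups $k_\infty/\fo$ and $\fo_p$ have volume $1$. Over a non-Archimedean field, smooth means locally constant.
\item $G=\mathrm{PGL}_n$, $V=\mathrm M_n/\text{scalars}$, and $g\cdot y=gyg^{-1}$. The group $\tG=V\rtimes G$ acts on $V$ by $(\upsilon,g)\cdot W=\upsilon+g\cdot W$.
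\item $\cG$ denotes $G$ or $\tG$, and $[\cG]=\cG(k)\backslash\cG(\A)$ has volume $1$. We have $\cG(\A)=\cG(k)\cG(k_\infty)\cG(\hat\fo)$. A \emph{window} is a set $\cC=\cC_\infty\times\cG(\hat\fo)$, where $\cC_\infty$ is a compact neighborhood of $1$ independent of $T$.
\item $\Omega_0$ is the ball of radius $\exp(-(\log T)^2)$ about $1$ in $\cG(k_\infty)$.
\item An object has \emph{polynomial level} if it is invariant under a principal congruence subgroup whose level has norm $T^{O(1)}$. The letter $S$ denotes a set of places containing $S_0$ with $\prod_{p\in S}|p|\le T^{O(1)}$. Thus $\#S=o(\log T)$.
\item $\sigma=10^4/n\le1/2$. Implied constants may depend on $\chi$, $w$, and other data fixed independently of $T$. All $o(1)$ terms refer to $T\to\infty$ and are uniform in the remaining parameters.
\end{itemize}

\section{The homogeneous space $X$ and its torus orbits}\label{sec:X}

\subsection{Measures and unfolding}\label{sec:unfold}
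Let $x_0$ be the companion matrix of $\chi$ and $H$ its centralizer in $G$. Then $[H]=\A_K^\times/K^\times\A^\times$ is compact, and we give it volume $1$.

Each of $X(k)$ and $X(k_v)$ is a single conjugacy class, and $X(\fo_p)$ is a single $G(\fo_p)$-orbit for $p\notin S_0$. Hence $X(\A)=H(\A)\backslash G(\A)$. We normalize $d\mu_\infty$ so that the quotient measure is $d\mu=d\mu_\infty\prod_pd\mu_p$. Here $d\mu_p$ is the quotient measure on $K_p^\times\backslash\mathrm{GL}_n(k_p)$, with both maximal compact subgroups of volume $1$.

There is a decomposition of $w$ as a sum of at most two functions
\[
(\psi*w_1)(y)=\int_{G(k_\infty)}\psi(g)w_1(g^{-1}\cdot y)\,dg,
\]
where $w_1$ is smooth, $\operatorname{supp}w_1\subset\operatorname{supp}w$, and $\psi$ has arbitrarily small compact support near $1$. For $k=\F(\mathsf t)$ this is clear, with $\psi$ smooth. For $k=\Q$ it follows from the parametrix identity \cite[Lemma 4.1]{Art}, with $\psi$ of any prescribed finite smoothness. We take the supports so small that $\operatorname{supp}\psi\cdot\operatorname{supp}w\subset \mathrm M^\circ$.

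Give $G(\hat\fo)$ volume $1$ and put $\Psi=\psi\otimes1_{G(\hat\fo)}$. Write $y\in X(\A)$ as $g_y^{-1}\cdot x_0$. By unfolding, the contribution of $\psi*w_1$ to $\mathcal S(\alpha)$ is
\begin{equation}\label{eq:unfold}
\int_{X(k_\infty)\times X(\hat\fo)}w_1(y_\infty/\tau)\,I_y(\alpha)\,d\mu(y),
\end{equation}
where
\[
I_y(\alpha)=\int_{[H]}\sum_{\gamma\in G(k)}\Psi(\gamma tg_y)\,e\big(\alpha(\gamma\cdot x_0)_{ij}\big)\,dt .
\]
The support in \eqref{eq:unfold} has measure $O(T^d)$ by Lemma \ref{lem:infinity}, whose proof is independent of the rest of the paper. From now on $y$ lies in this support, and $y_0=y_\infty/\tau$. Thus $y_0$ stays in a compact set of regular matrices, and $y_0^n=O(1/T)$ by the Cayley--Hamilton theorem.

We choose $g_{y,p}\in G(\fo_p)$ for $p\notin S_0$, and in a fixed compact set for $p\in S_0$. Identify the row space $k^n$ with $K=k(\theta)$ so that $x_0$ acts as $\theta$. We take $g_{y,\infty}$ to send $(\theta/\tau)^l$ to the $i$-th row of $y_0^l$ for $0\le l<n$. These rows form a basis which stays in a compact set of bases, so $|\det g_{y,\infty}|\asymp T^d$.

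\subsection{Torus orbits}
For $\cG=G$ put $h_0=g_y$. For $\cG=\tG$ take $\vartheta$ in a fixed bounded subset of $k_\infty$, and put
\[
h_0=(\vartheta x_0,g_y),\qquad Q=Q(\vartheta),
\]
with $\vartheta x_0$ placed at infinity. Let $\fm$ be the image of the measure on $[H]$ under $\iota(t)=th_0\in[\cG]$. It is invariant under right translation by $h_0^{-1}H(\A)h_0=g_y^{-1}H(\A)g_y$.

The lift $\tm$ of $\fm$ to $\cG(\A)$ is a sum of Haar measures on the sets $\gamma H(\A)h_0$, for $\gamma\in\cG(k)/H(k)$. We call these sets \emph{strands}. For every window $\cC$ we have $\tm(\cC)\ll1$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The intersection of a strand with a window has $\tm$-measure $O(T^{-d})$.
\item For every $\eta>0$ there is a window whose image in $[\cG]$ has $\fm$-measure at least $1-\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It suffices to bound the measure of the set of $t$ with $g_y^{-1}tg_y$ in a fixed compact set. The finite part of $t$ is then bounded. At infinity, $g_y^{-1}tg_y$ is represented by $\sum_{l<n}u_ly_0^l$, with $u_l\ll1$ and with determinant $u_0^n+O(1/T)$ bounded away from zero. So $t_\infty\in1+\sum_{1\le l<n}O(T^{-l})\theta^l$, and this set has measure $O(T^{-d})$.

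(2) As $[V]$ is compact, we may take $\cG=G$. Represent $t$ in a fixed compact subset of $\A_K^\times$, with $t_\infty$ in a compact set $\mathcal K$. The lattice attached to $tg_y$ is $\mathfrak a\,t_\infty g_{y,\infty}$, where $\mathfrak a\subset K$ is one of finitely many lattices. Its covolume is $\asymp T^d$.

If it has a non-zero vector of length at most $rT^{d/n}$, then $at_\infty\in\Pi$ for some non-zero $a\in\mathfrak a$. Here $\Pi\subset K\otimes k_\infty$ is the inverse image of a ball under $g_{y,\infty}$, and has volume $O(r^n)$. The measure of such $t$ is
\[
\ll\sum_{\mathfrak a}\int_\Pi\#(\mathfrak a\cap x\mathcal K^{-1})\frac{dx}{|\mathrm Nx|}\ll r^n.
\]
Indeed $\#(\mathfrak a\cap x\mathcal K^{-1})\ll|\mathrm Nx|$. The set is empty when $|\mathrm Nx|$ is small, and otherwise we may balance the components of $x$ by a unit preserving $\mathfrak a$ and count lattice points. Now apply Mahler's criterion.
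\end{proof}

\subsection{Averaging over prime ideals}
Let $\exp(\sqrt{\log T})\le P\le T^{O(1)}$. We choose a random prime $\fq$ of $K$ of norm $\asymp P$, having residue degree one over a prime $q\notin S$ of $k$, as follows.
\begin{itemize}
\item If $k=\Q$, the weight of $\fq$ is proportional to $\log \mathrm N\fq$ times a fixed smooth bump function of $\mathrm N\fq/P$.
\item If $k=\F(\mathsf t)$, we first choose one of $n$ consecutive degrees uniformly, and then $\fq$ uniformly in that degree.
\end{itemize}
Let $t_\fq\in H(k_q)$ be given by a uniformizer at $\fq$. Then
\[
s_\fq:=h_0^{-1}t_\fq h_0\in G(\fo_q)\operatorname{diag}(q,1,\dots,1)G(\fo_q).
\]
Independently, choose $t'$ uniformly in a neighborhood of $1$ in $H(k_\infty)$ of radius $\exp(-(\log T)^3)$. We use a cube in exponential coordinates if $k=\Q$, and a subgroup otherwise. Then $h_0^{-1}t'h_0$ lies within $T^{O(1)}\exp(-(\log T)^3)$ of $1$. Define
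\[
\cT f(t)=\mathbb E f(tt_\fq t').
\]

\begin{lemma}\label{lem:gap}
If $f\in L^2([H])$ has mean zero and polynomial level, then
$\|\cT f\|_2\le P^{-\sigma}(\log T)^{O(1)}\|f\|_2$.
\end{lemma}
\begin{proof}
It suffices to treat a non-trivial character $\kappa$ of polynomial level. If its analytic conductor exceeds $\exp((\log T)^4)$, the average over $t'$ gives the bound. Otherwise, for $k=\Q$, the bound for $\mathbb E\kappa(t_\fq)$ follows from the explicit formula \cite[Chapter 5]{IK} and assumption (4). The primes of higher residue degree, the ramified primes, and those over $S$ contribute $P^{-1/2}(\log T)^{O(1)}$.

For $k=\F(\mathsf t)$ we use Weil's Riemann hypothesis in the same way, unless $\kappa=\zeta^{\deg}$. In that case $\zeta^n=1$ by assumption (1), and the average over $n$ consecutive degrees vanishes.
\end{proof}

Assumption (4) enters the paper only through this lemma.

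\section{Equidistribution at small scales}\label{sec:small}

Put $J=\prod_{p\notin S}\cG(\fo_p)$. Let $B=B_S\times J$ be a set of polynomial level contained in a window.

\begin{theorem}\label{thm:flat}
Fix $\varepsilon>0$, and suppose that one of the following holds:
\begin{enumerate}
\item $\cG=G$ and $\vol B\ge T^{-d/2}$;
\item $\cG=\tG$, $Q\ge T^\varepsilon$, and $\vol B\ge Q^{-d/8}$.
\end{enumerate}
If $E\subset[\cG]$ satisfies $\vol(EB\Omega_0)\le T^{-\varepsilon}$, then $\fm(E)=o(1)$.
\end{theorem}

\subsection{Strands and sheets}
For $\cG=G$, the strand of $\gamma$ corresponds to $A=\gamma\cdot x_0\in X(k)$. For $\cG=\tG$, the strand of $(-M,\gamma)$ corresponds to $(A,M)\in X(k)\times V(k)$, and its points are $(\vartheta A-M,\gamma tg_y)$. If a strand meets a window, then $A$ and $M$ are integral, $\|A\|\ll T$, and $M=\vartheta A+O(1)$. In particular, the field $k[A]\subset\mathrm M_n(k)$ determines such a strand up to $O(1)$ choices. The \emph{torus of a strand} is the corresponding $\cG(k)$-conjugate of $H$.

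\begin{definition}
Let $\cG=\tG$ and $W\in V(k)$. The \emph{sheet} $\Sigma_W$ is the union of the strands whose torus fixes $W$. For the strand $(A,M)$ this means that $W+M=f(A)$ in $V$, for a unique $f\in k[x]$ with $\deg f<n$ and $f(0)=0$. We call $f$ the \emph{label} of the strand on $\Sigma_W$.
\end{definition}

If a strand lies on $\Sigma_W$ and $\Sigma_{W'}$ with $W\ne W'$, then $k[A]=k[W-W']$ by assumption (2). Lemma \ref{lem:basic} therefore gives, for a finite set $\cW\subset V(k)$ and a window $\cC$,
\begin{equation}\label{eq:bonf}
\sum_{W\in\cW}\tm(\Sigma_W\cap\cC)\ll1+(\#\cW)^2T^{-d}.
\end{equation}

Three strands form a \emph{generating triple} if $k[A_1]\ne k[A_2]$ and, when $\cG=\tG$, they do not lie on a common sheet.

\begin{lemma}\label{lem:generate}
Let $H_1,H_2,H_3$ be the tori of a generating triple of strands meeting a window. For all but $O(\log T)$ primes $p$, every element of $\cG(\F_p)$ is a product of $O(1)$ elements of $\bigcup_lH_l(\F_p)$.
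\end{lemma}
\begin{proof}
Let $\mathcal H$ be the smooth connected $k$-group generated by the three tori \cite[Proposition 2.2]{Bor}. Let $\fh$ be the smallest $\Ad\mathcal H$-stable subspace containing their Lie algebras. It is an ideal of $\Lie\mathcal H$ defined over $k$. We first show that $\fh=\Lie\cG$.

Diagonalize $A_1$. The image of $\fh$ in $\Lie G$ is spanned by the diagonal matrices and by the root vectors $E_{ab}$, with $(a,b)$ in a Galois-stable preorder on the roots of $\chi$. Since the Galois action is transitive, this preorder is an equivalence relation. It is not equality, because $k[A_1]\ne k[A_2]$. By assumption (2) it has a single class, so $\fh$ maps onto $\Lie G$.

Now let $\cG=\tG$. As $\mathfrak{pgl}_n$ is simple, $\fh\cap V$ is $V$ or $0$. In the second case $\fh$ is the graph of a derivation $\partial:\Lie G\to V$. After conjugation we may assume that $H_1$ is the diagonal torus of $G$. Then $\partial$ kills $\Lie H_1$ and commutes with $H_1$, so $\partial E_{ab}=c_{ab}E_{ab}$, with $c_{ac}=c_{ab}+c_{bc}$. Thus $\partial=\operatorname{ad}W$ for a unique $W\in V$, which is $k$-rational by linear algebra. Hence $\fh$ fixes $W$. This gives $[A_l,W+M_l]=0$ for all $l$, so the three strands lie on $\Sigma_W$, a contradiction.

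Consider the product map $(H_1\times H_2\times H_3)^N\to\cG$. After translation, the image of its differential at $(s_1,s_2,\dots)$ is spanned by the conjugates of the $\Lie H_l$ under the partial products $s_1\cdots s_r$. So the map is smooth at some point once $N$ is large.

For given $N$, this is an open condition on the triple in $X^3$ or $(X\times V)^3$, over the ring of $S_0$-integers. These open sets increase with $N$, so by Noetherianity one $N$ suffices. The complement of the open set is defined by finitely many fixed polynomials. One of them has a non-zero value of size $T^{O(1)}$ at our triple. Hence the product map is generically smooth modulo all but $O(\log T)$ primes.

For such a prime of large norm, the smooth locus contains a positive proportion of the $\F_p$-points of the source. Its fibers have the expected dimension and bounded degree, so the image has $\gg\#\cG(\F_p)$ points. A subset of positive density generates a subgroup of bounded index in a bounded number of steps. This subgroup contains a normal subgroup of bounded index. That normal subgroup contains the simple group $\mathrm{PSL}_n(\F_p)$, and hence also $V(\F_p)$ if $\cG=\tG$. Finally $H_1(\F_p)$ maps onto $\mathrm{PGL}_n(\F_p)/\mathrm{PSL}_n(\F_p)$, by surjectivity of the norm.
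\end{proof}

\subsection{A criterion for equidistribution}
Let $\nu_S$ be the normalized characteristic function of $B_S$, convolved on the right with a rescaled smooth probability density supported in $\Omega_0$. For $k=\F(\mathsf t)$ we use the uniform density on the group $\Omega_0$. For a finite set $\cQ$ of primes outside $S$, let $J(\cQ)$ be the kernel of $J\to\prod_{q\in\cQ}\cG(\F_q)$. Let $\nu_\cQ$ be the product of $\nu_S$ with the normalized characteristic function of $J(\cQ)$.

Choose $t\in[H]$ uniformly and, independently, $\omega$ with law $\nu_S$. The random point
\[
Z_\cQ=\iota(t)\,\omega\in[\cG]/J(\cQ)
\quad\text{has density}\quad
\rho_\cQ(z)=\int\nu_\cQ(h^{-1}z)\,d\tm(h).
\]
Represent $Z_\cQ$ by $z\in\cG(k_\infty)\times\cG(\hat\fo)$, with $z_p=1$ outside $S\cup\cQ$. There is a unique lift $h$ of $\iota(t)$ with $h\omega\in zJ(\cQ)$. Its conditional law given $Z_\cQ$ is
\begin{equation}\label{eq:cond}
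\rho_\cQ(z)^{-1}\nu_\cQ(h^{-1}z)\,d\tm(h).
\end{equation}
By Lemma \ref{lem:basic}(2), for each $\eta>0$ we can choose the representatives so that, with probability at least $1-2\eta$,
\begin{equation}\label{eq:good}
\rho_\cQ(z)\ge\eta\ \text{ and the measure \eqref{eq:cond} is supported in a window }\cC_\eta .
\end{equation}

\begin{proposition}\label{prop:criterion}
Suppose that three strands sampled independently from \eqref{eq:cond}, with the same random $z$, form a generating triple with probability $1-o(1)$, uniformly over $\cQ$ with $[J:J(\cQ)]\le\exp((\log T)^{4/5})$. Then the conclusion of Theorem \ref{thm:flat} holds.
\end{proposition}
\begin{proof}
Choose $p\notin S$ uniformly among the primes with $(\log T)^3\le|p|\le(\log T)^4$ that have a factor of residue degree one in $K$. There are more than $(\log T)^2$ of them. Since $\cG(k)$ acts freely on $\cG(k_\infty)$, the fibers of
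\[
[\cG]/J(\cQ\cup p)\to[\cG]/J(\cQ)
\]
are $\cG(\F_p)$-torsors. The conditional law of $Z_{\cQ\cup p}$ given $Z_\cQ$, centered at $\iota(t)\omega$, is the probability vector
\[
\lambda_\cQ(t,\omega)(g)=\frac{\rho_{\cQ\cup p}(\iota(t)\omega g)}{\#\cG(\F_p)\,\rho_\cQ(\iota(t)\omega)},\qquad g\in\cG(\F_p).
\]

\emph{Step 1: for suitable $\cQ$, the vector $\lambda_\cQ$ hardly depends on $t$.}
Take $P=\exp(\sqrt{\log T})$ and independent random primes $\fq_1,\fq_2,\dots$ as in the definition of $\cT$. The conditional Shannon entropy of $Z_{\cQ\cup p}$ given $Z_\cQ$ is $O(\log\log T)$, and does not increase when $\cQ$ is enlarged. So there is $r\le(\log T)^{1/4}$ such that its expected decrease from $\cQ=\{q_1,\dots,q_r\}$ to $\cQ\cup q$, with $q=q_{r+1}$, is $o(1)$. This $\cQ$ is independent of $p$ and satisfies the required index bound. Pinsker's inequality gives
\[
\mathbb E\|\lambda_\cQ(t,\omega)-\lambda_{\cQ\cup q}(t,\omega)\|_1=o(1).
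\]

We may assume $q\notin\cQ$. Conjugation by $s_\fq^{\pm1}$ takes $J(\cQ\cup q)$ into $J(\cQ)$. Thus $Z_{\cQ\cup q}$ also determines $\iota(tt_\fq)\omega=\iota(t)\omega s_\fq$ modulo $J(\cQ)$, compatibly with the action of $\cG(\fo_p)$. Replacing $t$ by $tt_\fq$ does not change the law of $Z_{\cQ\cup p}$, and so does not change its conditional entropy. The same estimate therefore holds with $\lambda_\cQ(tt_\fq,\omega)$ in place of $\lambda_\cQ(t,\omega)$.

Multiplication by $t'$ has a negligible effect. For $k=\F(\mathsf t)$ it has none. For $k=\Q$ this follows from \eqref{eq:good}, since on a window $\rho_\cQ$ and $\rho_{\cQ\cup p}$ have Lipschitz constants $\exp(O((\log T)^2))$. Writing $\lambda=\lambda_\cQ$, we obtain
\[
\mathbb E\|\lambda(tt_\fq t',\omega)-\lambda(t,\omega)\|_1=o(1).
\]
Apply Lemma \ref{lem:gap} to the vector-valued function $t\mapsto\sqrt{\lambda(t,\omega)}$, which has polynomial level, and use
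\[
\|\sqrt\lambda-\sqrt{\lambda'}\|_2^2\le\|\lambda-\lambda'\|_1\le2\|\sqrt\lambda-\sqrt{\lambda'}\|_2 .
\]
It follows that the variance in $t$ of $\sqrt{\lambda(t,\omega)}$ has expectation $o(1)$.

\emph{Step 2: the vector $\lambda$ is nearly uniform.}
For $s\in H(\fo_p)$, the vector $\lambda(ts,\omega)$ is a left translate of $\lambda(t,\omega)$ by the reduction of $h_0^{-1}sh_0$. By Step 1, $\lambda$ is within $o(1)$ of its average over all these translations, with probability $1-o(1)$.

Let $\pi_z$ be the law of $h_p$ modulo $p$ under \eqref{eq:cond}. Then $\lambda(t,\omega)(g)=\pi_z(h_pg)$. If $h=\gamma th_0$, then $h(h_0^{-1}sh_0)h^{-1}=\gamma s\gamma^{-1}$. So with probability $1-o(1)$, every $\F_p$-point of the torus of the sampled strand moves $\pi_z$ by $o(1)$ in $\ell^1$.

The same holds for three sampled strands at once. They are independent of $p$, so with probability $1-o(1)$ the conclusion of Lemma \ref{lem:generate} holds at $p$. Then every element of $\cG(\F_p)$ moves $\pi_z$ by $o(1)$. Hence $\mathbb E\|\rho_{\cQ\cup p}-\rho_\cQ\|_1=o(1)$. Averaging over $\prod_{q\in\cQ}\cG(\fo_q)$, we find a prime $p$ in our range with
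\[
\|\rho_{\{p\}}-\rho\|_1=o(1),\qquad\text{where }\rho=\rho_\emptyset .
\]

\emph{Step 3: conclusion.}
Let $s=s_{\mathfrak p}$ for a factor $\mathfrak p$ of $p$ of residue degree one. Both $J\cap sJs^{-1}$ and $J\cap s^{-1}Js$ contain $J(\{p\})$. So the densities of $\iota(t)\omega$ modulo these two groups are both within $o(1)$ of $\rho$ in $L^1$. They are translates of one another by $s$, because the law of $\iota(t)\omega$ is $s$-invariant. Therefore $\|s\sqrt\rho-\sqrt\rho\|_2=o(1)$.

Write $\sqrt\rho=\phi_0+\phi_1$, where $\phi_0$ is the projection to the $\mathrm{SL}_n(k_p)$-invariant vectors. In a unitary representation of $G(k_p)$ without such vectors, every $G(\fo_p)$-fixed vector satisfies
\[
|\langle s\phi_1,\phi_1\rangle|\ll|p|^{-1/3}\|\phi_1\|_2^2
\]
by \cite[Theorem 1.1]{Oh}. Thus $\|\phi_1\|_2=o(1)$.

By the Mautner phenomenon and strong approximation, $\phi_0$ is a combination of functions $\kappa\circ\det$, where $\kappa$ is an idele class character of $k$ with $\kappa^n=1$, unramified outside $S$. There are $T^{o(1)}$ such characters, so $|\phi_0|\le T^{o(1)}$. Finally,
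\[
\fm(E)\le\int_{EB\Omega_0}\rho\le T^{o(1)}\vol(EB\Omega_0)+o(1)=o(1).\qedhere
\]
\end{proof}

\subsection{The case that $\cG=G$}
Under \eqref{eq:good}, Lemma \ref{lem:basic}(1) shows that the conditional probability of $k[A_1]=k[A_2]$ is
\begin{equation}\label{eq:same}
\ll_\eta T^{-d}\,[J:J(\cQ)]/\vol B=o(1).
\end{equation}
Letting $\eta\to0$ and applying Proposition \ref{prop:criterion} proves Theorem \ref{thm:flat}(1).

\subsection{The case that $\cG=\tG$}\label{sec:bundle}
Here $Q\ge T^\varepsilon$. The estimate \eqref{eq:same} still holds, and it remains to rule out concentration on sheets. Given a label $f$ and a window $\mathcal D$, put
\[
\xi=h_0^{-1}\cdot f(x_0)=f(y)-\vartheta y_\infty\in V(\A),\qquad
\cN=\{g\in G(\A)\mid(\xi-g\cdot\xi,\,g)\in\mathcal D\}.
\]

\begin{lemma}\label{lem:volume}
If $f$ has height $T^{O(1)}$, then $\vol\cN\le T^{o(1)}Q^{-2d}$.
\end{lemma}
\begin{proof}
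Let $D=\max(1,\deg f)$, and let $b$ be the least common denominator of the coefficients of $f$. Write $f-\vartheta x=\sum c_lx^l$, and put $R=\max(1,\max_l|c_l|T^l)$.

If $Y$ is a regular matrix over a field and $F$ is a non-constant polynomial of degree at most $D$, then every eigenspace of $F(Y)$ has dimension at most $D$. So the centralizer of $F(Y)$ has dimension at most $nD$, and $\operatorname{ad}F(Y)$ has rank at least $n(n-D)$.

For $p\mid b$ outside $S_0$, apply this modulo $p$ to $F=bf$ and $Y=y_p$. The condition $g\cdot F(y_p)\equiv F(y_p)\pmod b$ then has volume at most $4|b|_p^{n(n-D)}$ in $G(\fo_p)$.

At the places of $S_0$, normalize the polynomial to have norm $1$. The polynomial and the matrix ($y_p$ or $y_0$) then range over compact sets, and $g\mapsto g\cdot F(Y)$ has rank at least $n(n-D)$ everywhere. This gives the bounds $O(|b|_p^{n(n-D)})$ at finite places and $O(R^{-n(n-D)})$ at infinity. Altogether
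\[
\vol\cN\le T^{o(1)}(|b|R)^{-n(n-D)}.
\]
If $D=1$, then $|b|R\ge Q$ by the definition of $Q$. If $D\ge2$, then $|b|R\ge T^D$ and $D(n-D)\ge n-1$. The lemma follows in both cases.
\end{proof}

\begin{lemma}\label{lem:sheets}
If $\#\cW\le Q^{d/4}$ and $\cC$ is a window, then $\tm\big(\cC\cap\bigcup_{W\in\cW}\Sigma_W\big)=o(1)$.
\end{lemma}
\begin{proof}
Suppose otherwise. Along a sequence $T\to\infty$, the $t\in[H]$ for which $\iota(t)$ has a lift in this set then have measure at least some $\eta>0$. Choose a window $\cC'\supset\cC$ whose image has $\fm$-measure at least $1-\eta/2$.

Use $\cT$ with $S=S_0$ and $P=\exp(\sqrt{\log T})$. Let $\cW'$ consist of $\cW$ and its translates by the elements of $\tG(k)$ lying in $\cC'(\cC\Omega_0s_\fq)^{-1}$ for some $\fq$. There are $P^{O(1)}$ such elements, so $\#\cW'\le T^{o(1)}Q^{d/4}$.

Let $E_f\subset[H]$ be the set of $t$ such that $\iota(t)$ has a lift in $\cC'$ with label $f$ on some $\Sigma_W$, $W\in\cW'$. By \eqref{eq:bonf}, $\sum_f\vol E_f\ll1$. Labels are unchanged by moving along a strand, and by translating a strand and its sheet by $\tG(k)$. Our choice of $\cW'$ therefore gives
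\[
\sum_f\langle1_{E_f},\cT1_{E_f}\rangle\ge\eta/2.
\]
By Lemma \ref{lem:gap}, the left side is $\sum_f(\vol E_f)^2+o(1)$. Hence $\vol E_f\gg1$ for a single label $f$.

Since $\#\cW'\cdot T^{-d}=o(1)$, some $\Sigma_W$ contains two strands meeting $\cC'$, with label $f$ and with $k[A_1]\ne k[A_2]$. Then $W$ is the unique solution of the linear system $[A_l,W+M_l]=0$, $l=1,2$. So $W$ and $f$ have height $T^{O(1)}$.

A point $h$ with label $f$ on $\Sigma_W$ satisfies $h\cdot\xi=W$. If $h,h'\in\cC'$ are two such points, then $h^{-1}h'$ fixes $\xi$. Taking $\mathcal D=\cC'^{-1}\cC'$, we see that the image $E$ of $\iota(E_f)$ in $[G]$ is covered by $\#\cW'$ sets of the form $x\cN$.

The set $\cN$ has polynomial level. It is the inverse image of a window under a homomorphism, so $\cN^3$ is covered by $O(1)$ translates of $\cN$. Take $B=\cN$ if $\vol\cN\ge T^{-d/2}$. Otherwise take a union of disjoint translates $\cN g_l$, chosen greedily with bounded $g_l\in G(k_\infty)\prod_{p\in S}G(\fo_p)$, of total volume between $T^{-d/2}$ and $2T^{-d/2}$. Here $S$ consists of $S_0$ and the primes dividing the denominator of $f$. As $g_l\Omega_0g_l^{-1}\subset\cN$, Lemma \ref{lem:volume} gives
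\[
\vol(EB\Omega_0)\ll\#\cW'\cdot\vol B\le T^{o(1)}Q^{d/4}(Q^{-2d}+T^{-d/2}).
\]
This is bounded by a negative power of $T$. By Theorem \ref{thm:flat}(1), $\vol E_f=o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}(2)]
Fix $\eta>0$. Under \eqref{eq:good}, a sheet of conditional probability at least $\eta$ satisfies
\[
\tm(\Sigma_W\cap\cC_\eta)\ge\eta^2\vol B/[J:J(\cQ)]\ge T^{-o(1)}Q^{-d/8}.
\]
By \eqref{eq:bonf}, fewer than $Q^{d/4}$ sheets satisfy this inequality. By Lemma \ref{lem:sheets}, the first sampled strand lies on one of them with probability $o(1)$.

If $k[A_1]\ne k[A_2]$, the first two strands have at most one common sheet. When that sheet has conditional probability less than $\eta$, the third strand lies on it with probability less than $\eta$. Together with \eqref{eq:same}, this shows that the triple is generating with probability at least $1-3\eta-o(1)$. Now apply Proposition \ref{prop:criterion}.
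\end{proof}

\subsection{A polynomial bound}
\begin{corollary}\label{cor:tail}
Let $B=\Omega\times K'$ satisfy one of the hypotheses of Theorem \ref{thm:flat}, where $\Omega\supset\Omega_0$ is a symmetric ball and $K'$ is a principal congruence subgroup of $\cG(\hat\fo)$. Let $T^\varepsilon\le P\le T^{O(1)}$. If $E\subset[\cG]$ is open and $K'$-invariant, and $\vol(E\Omega^3)\ll P^{-2n}$, then
\[
\fm(E)\le P^{-2\sigma}T^{o(1)}.
\]
\end{corollary}
\begin{proof}
Let $E_0=\iota^{-1}(E)$, and let $E_1$ be the set of all $tt_\fq t'$ with $t\in E_0$. There are $O(P)$ primes $\fq$. Each double coset $\cG(\fo_q)s_\fq\cG(\fo_q)$ consists of $O(P^{2n-2})$ cosets. Hence
\[
\vol(\iota(E_1)B\Omega_0)\ll P^{2n-1}\vol(E\Omega^3)\ll P^{-1},
\]
and $\vol E_1=o(1)$ by Theorem \ref{thm:flat}. Since $\cT1_{E_1}=1$ on $E_0$, Lemma \ref{lem:gap} gives
\[
\fm(E)=\langle1_{E_0},\cT1_{E_1}\rangle\le o(1)\,\fm(E)+P^{-\sigma}T^{o(1)}\fm(E)^{1/2}.\qedhere
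\]
\end{proof}

\section{Exponential sums on $X$}\label{sec:sums}

We take $\alpha$ in a fixed bounded fundamental domain for $\fo$. For $1\le L\le T^{1/20}$, consider the random matrix
\[
u=1+\sum_{n/2\le l<n}u_ly_0^l,
\]
where the $\lfloor n/2\rfloor$ coefficients $u_l\in k_\infty$ are independent and uniform in $|u_l|\le L$. It commutes with $y_\infty$, so right translation by $u$ preserves $\fm$. Since $y_0^n=O(1/T)$, two such matrices satisfy
\begin{equation}\label{eq:u}
\|u^{\pm1}\|\ll L,\qquad \det u=1+o(1),\qquad u^{-1}u'=1+\sum_l(u_l'-u_l)y_0^l+o(1).
\end{equation}

\subsection{The minor arcs}
\begin{proposition}\label{prop:minor}
If $Q(\alpha)\ge T^\varepsilon$, then $I_y(\alpha)\ll Q(\alpha)^{-3}$. By \eqref{eq:unfold}, this implies Proposition \ref{prop:intro}.
\end{proposition}
\begin{proof}
Take $\cG=\tG$ and $\vartheta=\alpha/n$, so that $Q\asymp Q(\alpha)$. The linear form $\ell(\upsilon)=n\upsilon_{ij}-\delta_{ij}\tr\upsilon$ is defined on $V$. Put
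\[
F(\upsilon,g)=\sum_{\gamma\in G(k)}\Psi(\gamma g)\,e(\ell(\gamma\cdot\upsilon)).
\]
This is a bounded function on $[\tG]/\tG(\hat\fo)=\tG(\fo)\backslash\tG(k_\infty)$, and $|I_y(\alpha)|=|\fm(F)|$. Set
\[
L=Q^{1/80},\qquad r=\lfloor n/4\rfloor,\qquad \Phi(x)=\mathbb E_uF(xu).
\]
Then $\fm(F)=\fm(\Phi)$. On $\tG(k_\infty)$ we have
\[
\Phi(\upsilon,g)=\sum_{\gamma\in G(\fo)}C_\gamma(g)\,e(\ell(\gamma\cdot\upsilon)),\qquad C_\gamma(g)=\mathbb E_u\psi(\gamma gu),
\]
and $\sum_\gamma|C_\gamma(g)|\ll1$.

Lift $\gamma$ to $\mathrm{GL}_n(\fo)$. Let $\mathbf r_\gamma$ be its $i$-th row and $\mathbf c_\gamma$ the $j$-th column of its inverse. We claim that for every subspace $U\subset k^n$ of dimension at most $r$,
\begin{equation}\label{eq:escape}
\sum_{\gamma:\ \mathbf r_\gamma\in U}|C_\gamma(g)|\ll L^{-r},
\end{equation}
uniformly in $g$ and $U$, and likewise for the columns.

To see this, represent $g$ by a matrix with $|\det g|\asymp1$. We may assume that $\psi(\gamma_0gu_0)\ne0$ for some $\gamma_0$ and $u_0$. Then the non-zero vectors of the lattice $\fo^ngu_0$ have length $\gg1$. If $\psi(\gamma gu)\ne0$, then $\|\mathbf r_\gamma gu_0\|\ll L$ by \eqref{eq:u}. So only $O(L^r)$ rows $\mathbf r\in U$ can occur.

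For a fixed row $\mathbf r$, the vector $\mathbf rgu$ must be the $i$-th row of a bounded representative of a point of $\operatorname{supp}\psi$. It is therefore bounded and uniformly cyclic for $y_0$, because $\operatorname{supp}\psi\cdot\operatorname{supp}w$ is a compact subset of $\mathrm M^\circ$. If this holds for both $u$ and $u'$, then \eqref{eq:u} forces $u_l-u'_l\ll1$ for all $l$. It thus holds with probability $O(L^{-\lfloor n/2\rfloor})$. As $\lfloor n/2\rfloor\ge2r$ and $\sum_\gamma|\psi(\gamma gu)|\ll1$, we obtain \eqref{eq:escape}. The argument for columns is the same.

Now expand $|\Phi|^{2r}$ and integrate over $\upsilon\in V(k_\infty)/V(\fo)$. The only terms that survive satisfy
\[
\sum_{l=1}^{r}\mathbf c_{\gamma_l}\mathbf r_{\gamma_l}=\sum_{l=r+1}^{2r}\mathbf c_{\gamma_l}\mathbf r_{\gamma_l}.
\]
By Sylvester's rank inequality, either the $2r$ rows or the $2r$ columns span a space of dimension at most $r$. In that family, $r$ of the vectors lie in the span of the other $r$. Applying \eqref{eq:escape} to each of them gives
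\begin{equation}\label{eq:moment}
\int_{[\tG]}|\Phi|^{2r}\ll L^{-r^2}.
\end{equation}

Let $\Omega\subset\tG(k_\infty)$ be a symmetric ball of radius $cL^{-2}$, with $c>0$ small. Then \eqref{eq:moment} remains true for $\sup_{\omega\in\Omega^3}|\Phi(x\omega)|$. For $k=\F(\mathsf t)$ this holds because $\|\Ad u^{-1}\|\ll L^2$ makes $\Phi$ invariant under $\Omega$. For $k=\Q$, differentiating $F$ only replaces $\psi$ by a function with no larger support. So the proof of \eqref{eq:moment} applies to $L^{-2a}$ times any derivative of $\Phi$ of bounded order $a$, and Sobolev's inequality gives the claim.

For $E=\{|\Phi|>Q^{-3}\}$ and $P=Q^{n/5000}$, we conclude that
\[
\vol(E\Omega^3)\ll Q^{6r-r^2/80}\le Q^{-n^2/2500}=P^{-2n},
\]
since $n\ge20000$. Also $\vol\Omega\asymp Q^{-(n^2-1)/20}$, which is much larger than $Q^{-d/8}$. Corollary \ref{cor:tail} gives $\fm(E)\le Q^{-4}T^{o(1)}$. As $\Phi$ is bounded, $\fm(\Phi)\ll Q^{-3}$.
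\end{proof}

\subsection{The major arcs}
Write $\alpha=a/b+\beta$. For $x\in X(k_\infty)\times X(\hat\fo)$, put
\[
e_\alpha(x)=e\big(\beta(x_\infty)_{ij}\big)\,e\big(a(x_{\mathrm{fin}})_{ij}/b\big),
\]
where the second factor is defined through $\hat\fo/b\hat\fo=\fo/b\fo$.

\begin{proposition}\label{prop:major}
There is $\delta_1>0$ such that, if $|b|\le T^{\delta_1}$ and $|\beta|\le T^{\delta_1-1}$, then
\[
\mathcal S(\alpha)=\int_{X(k_\infty)\times X(\hat\fo)}w(x_\infty/\tau)e_\alpha(x)\,d\mu(x)+O(T^{d-\delta_1}).
\]
\end{proposition}
\begin{proof}
Take $\cG=G$ and
\[
F(g)=\sum_{\gamma\in G(k)}\Psi(\gamma g)\,e_\alpha(\gamma g\cdot y).
\]
Then $I_y(\alpha)=\fm(F)$. The function $F$ is bounded and is invariant under the principal congruence subgroup $K'$ of level $b$. By \eqref{eq:unfold}, it suffices to prove that $\fm(F)=\int_{[G]}F+O(T^{-\delta_1})$.

Write $F=F_0+F_1$, where $F_0$ is the projection to the $\mathrm{SL}_n(k_\infty)$-invariant functions. It is bounded, and by strong approximation it is a combination of functions $\kappa\circ\det$ with $\kappa^n=1$.

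If $\kappa$ is ramified at a finite prime $p$, its coefficient vanishes. Indeed, in the unfolded integral we may multiply on the left by a diagonal matrix with a unit of $\fo_p$ in one position outside $\{i,j\}$ and $1$ elsewhere. This preserves $\Psi$ and $e_\alpha$. The same device removes the ramified Brauer classes in \cite{WX,JL}.

The only other non-trivial $\kappa$ are powers of a degree character, when $k=\F(\mathsf t)$. They are non-trivial on norms from $K$ by assumption (1), so $\fm(\kappa\circ\det)=0$. Thus $\fm(F_0)=\int_{[G]}F$.

Put $L=T^{1/20}$ and $\Phi(x)=\mathbb E_uF_1(xu)$. The decay of matrix coefficients \cite[Theorem 1.1]{Oh}, in its usual form for smooth vectors, gives
\[
\langle gF_1,F_1\rangle\ll T^{O(\delta_1)}\|g\|^{-c_0}\qquad(g\in\mathrm{SL}_n(k_\infty))
\]
for some $c_0>0$ depending only on $n$. By \eqref{eq:u}, we have $\|u^{-1}u'\|\gg L^{1/2}$ outside an event of probability $O(L^{-1/2})$. So $\|\Phi\|_2^2\ll T^{O(\delta_1)-2c}$ with $c>0$ independent of $\delta_1$.

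Let $\Omega\subset G(k_\infty)$ have radius $L^{-3}$, and let $E=\{|\Phi|>T^{-\delta_1}\}$. Translation by $\Omega^3$ changes $\Phi$ by $O(T^{\delta_1}/L)$. For small $\delta_1$, Chebyshev's inequality therefore gives $\vol(E\Omega^3)\ll T^{-c}$. Moreover
\[
\vol(\Omega\times K')\gg T^{-(3/20+\delta_1)(n^2-1)},
\]
which is much larger than $T^{-d/2}$. Corollary \ref{cor:tail} with $P=T^{c/2n}$ gives $\fm(E)\le T^{-c\sigma/n+o(1)}$. Taking $\delta_1<c\sigma/n$, we get $\fm(F_1)=\fm(\Phi)\ll T^{-\delta_1}$.
\end{proof}

\section{Computation of local integrals}\label{sec:local}

\begin{lemma}\label{lem:finite}
For $\xi\in k_p$ with $|\xi|_p>1$,
\[
\Big|\int_{X(\fo_p)}e_p(\xi y_{ij})\,d\mu_p(y)\Big|\le C_p|\xi|_p^{3-n},
\]
where $C_p=4$ for $p\notin S_0$. The density $\cO_p$ is continuous and strictly positive on $\fo_p$, and $\cO_p=1+O(|p|^{4-n})$ for $p\notin S_0$.
\end{lemma}
\begin{proof}
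It suffices to bound the average of $e_p(\xi A_{ij})$, where $A=g\cdot y$, the point $y\in X(\fo_p)$ is fixed, and $g$ is uniform in $\mathrm{GL}_n(\fo_p)$.

Multiplying $g$ on the left by $1+\sum_{l\ne i,j}x_lE_{il}$ replaces $A_{ij}$ by $A_{ij}+\sum_{l\ne i,j}x_lA_{lj}$. Averaging over $x_l\in\fo_p$ bounds our average by the probability that $\xi A_{lj}\in\fo_p$ for all $l\ne i,j$.

Let $v$ be the $j$-th column of $g^{-1}$. Let $v'$ be the $i$-th column if $i\ne j$, and any other column if $i=j$. The event above implies that
\[
(y-\lambda)v\equiv\lambda'v'\pmod{\xi^{-1}}
\]
for one of $|\xi|_p^2$ pairs of residues $(\lambda,\lambda')$. Since $y$ is regular, $y-\lambda$ has a minor of order $n-1$ which is bounded away from zero, and which is a unit if $p\notin S_0$. The pair $(v,v')$ has density at most $4$ in $\fo_p^{2n}$. So each congruence has probability at most $C_p|\xi|_p^{1-n}$.

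This proves the inequality. Continuity and the estimate for $\cO_p$ follow by Fourier inversion, since $\mu_p(X(\fo_p))=1$ for $p\notin S_0$.

For positivity, take $y=x_0$, whose orbit is open. With positive probability, $v$ and $x_0v$ are independent modulo $p$. Given $v$, the $i$-th row $\mathbf r$ of $g$ is uniform among the primitive rows with $\mathbf rv=\delta_{ij}$. As $n\ge3$, the density of $\mathbf rx_0v$ is then bounded below on $\fo_p$.
\end{proof}

\begin{lemma}\label{lem:infinity}
There is a smooth function $\mathcal J$ on $k_\infty^2$, with bounded support in the first variable, such that
\[
\cO_\infty(m)=T^{d-1}\mathcal J(m/\tau,1/\tau).
\]
If $w\ge0$ and $w(Y)>0$ for a nilpotent matrix $Y$, then $\mathcal J(Y_{ij},0)>0$.
\end{lemma}
\begin{proof}
By invariance, $d\mu_\infty$ is a constant multiple of the Leray measure on the fiber over $\chi$ of the characteristic polynomial map. Scaling by $\tau$ multiplies Leray measures by $T^{n^2-n(n+1)/2}=T^d$.

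At a regular matrix $Y$, the differentials of the coefficients of the characteristic polynomial span the forms $\tr(Y^l\,dY)$, $0\le l<n$. If $Y\in \mathrm M^\circ$, then $E_{ji}$ does not commute with $Y$. So $Y\mapsto(\chi_Y,Y_{ij})$ is a submersion on $\mathrm M^\circ$, and the image of $w(Y)\,dY$ has a smooth compactly supported density. Evaluating this density at $(\tau^{-n}\chi(\tau x),m/\tau)$ proves both assertions.
\end{proof}

\section{Main Result}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By orthogonality,
\[
N(m,\tau)=\int_{k_\infty/\fo}\mathcal S(\alpha)e(-\alpha m)\,d\alpha .
\]
Put $\delta=\delta_1/3$. The set $\{Q(\alpha)\le R\}$ has measure $O(R^2/T)$. By Proposition \ref{prop:intro} and a dyadic decomposition, the range $Q(\alpha)>T^\delta$ contributes $O(T^{d-1-\delta})$.

The remaining range is the disjoint union, over reduced fractions $a/b\in k/\fo$ with $|b|\le T^\delta$, of the arcs $|\alpha-a/b|\le T^{\delta-1}/|b|$. On these arcs Proposition \ref{prop:major} gives
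\[
\mathcal S(a/b+\beta)=C(a/b)\,\widehat{\cO}_\infty(\beta)+O(T^{d-3\delta}),
\]
where
\[
C(a/b)=\int_{X(\hat\fo)}e(ay_{ij}/b)\prod_pd\mu_p,\qquad
\widehat{\cO}_\infty(\beta)=\int_{k_\infty}\cO_\infty(x)e(\beta x)\,dx .
\]
The arcs have total measure $O(T^{2\delta-1})$, so the error terms contribute $O(T^{d-1-\delta})$.

By Lemmas \ref{lem:finite} and \ref{lem:infinity}, we have $C(a/b)\ll|b|^{4-n}$ and $\widehat{\cO}_\infty(\beta)\ll T^d(1+T|\beta|)^{-2}$. We may therefore extend the integrals to all $\beta$ and the sum to all $a/b$, again with error $O(T^{d-1-\delta})$. Fourier inversion on $k_\infty$ and on $\hat\fo$ evaluates the result:
\[
\int_{k_\infty}\widehat{\cO}_\infty(\beta)e(-\beta m)\,d\beta\sum_{a/b\in k/\fo}C(a/b)e(-am/b)=\cO_\infty(m)\prod_p\cO_p(m).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) Let $Y$ be a regular nilpotent matrix with cyclic column vector $v$. Choose a row $\mathbf r$ with $\mathbf rv=\delta_{ij}$, $\mathbf rYv=0$, and $\mathbf rY^{n-1}v\ne0$. Then $\mathbf r$ is cyclic too. After a change of basis and a scaling, we get an arbitrarily small nilpotent matrix in $\mathrm M^\circ$ whose $(i,j)$-entry is zero. Take $0\le w\le1$, supported in the unit ball and positive at this matrix. By Lemmas \ref{lem:finite} and \ref{lem:infinity}, the main term of Theorem \ref{thm:main} is $\gg T^{d-1}$ for $|m|\le cT$.

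(2) Multiply the formula of Theorem \ref{thm:main} by $\Lambda(m)$ and sum over $|m|\ll T$. The errors contribute $O(T^{d-\delta})$. By Lemma \ref{lem:finite}, $\prod_p\cO_p$ is continuous on $\hat\fo$, and hence is a uniform limit of periodic functions. We may thus apply the prime number theorem in fixed residue classes, also fixing boundedly many leading coefficients when $k=\F(\mathsf t)$. The sum of the main terms is
\[
\int_{k_\infty}\cO_\infty(x)\,dx\ \prod_p\frac{1}{1-|p|^{-1}}\int_{\fo_p^\times}\cO_p(x)\,dx+o(T^d).
\]
The first term is the expression in the statement, and it is $\gg T^d$ by Lemmas \ref{lem:finite} and \ref{lem:infinity}.
\end{proof}

\end{document}
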